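\documentclass{amsart}
\usepackage{amssymb, amsmath}

\newcommand{\cx}{\mathrm{C}(X)}
\newcommand{\e}{\epsilon}
\newcommand{\G}{\Gamma}
\newcommand{\cut}{\mathrm{cut}}

\newtheorem{thrm}{Theorem}[section]
\newtheorem{lemma}[thrm]{Lemma}
\newtheorem{cor}[thrm]{Corollary}
\newtheorem{prop}[thrm]{Proposition}

\theoremstyle{definition}
\newtheorem{defn}[thrm]{Definition}

\begin{document}

\title[Amenable normalisers and stable rank one]{Stable rank one for simple
C$^*$-algebras with an amenable group of normalisers}
\author{Claude}
\date{Autonomous unpublished manuscript}


\subjclass[2020]{Primary 46L05; secondary 46L55, 37B05.}

\keywords{Stable rank, crossed products, amenable groups, AH algebras}

\begin{abstract}
We consider unital C$^*$-algebras generated by a maximal abelian subalgebra and
a countable amenable group of unitaries normalising it, and prove that the simple
ones have stable rank one. This extends the theorem of Elliott, Ho, and Toms on
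diagonal AH algebras, and shows that every simple crossed product $\cx\rtimes\G$
with $X$ compact and $\G$ countable and amenable has stable rank one. We assume
neither freeness, nor the uniform Rokhlin property, nor comparison, nor any bound
on dimension. In the infinite-dimensional case the conclusion survives tensoring
with any simple unital C$^*$-algebra which has a tracial state.
\end{abstract}

\maketitle

\section{Introduction}

Let $A$ be a unital C$^*$-algebra and let $D\cong\cx$ be a maximal abelian
C$^*$-subalgebra. Suppose that $\G$ is a countable group of unitaries of $A$,
amenable as a discrete group, such that
\[
uDu^*=D \ \ (u\in\G) \qquad\text{and}\qquad A=\mathrm{C}^*(D\cup\G).
\]
We then call $(D,\G)$ an {\it amenable frame} for $A$.

Two well-known families of algebras have such frames. In an AH algebra with
diagonal connecting maps, the diagonal matrices supply $D$ and the permutation
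matrices form a locally finite group $\G$. Elliott, Ho, and Toms proved that these
algebras have stable rank one if they are simple and unital (\cite{EHT}). The second
family consists of the crossed products $\cx\rtimes\G$ of topologically free actions
of amenable groups. For minimal actions, stable rank one is known when
$\G=\mathbb{Z}$ (\cite{AL}), when the action is free and $\G$ is $\mathbb{Z}^d$ or,
more generally, has finite conjugacy classes (\cite{LN}, \cite{Na}), and when the
action is free and $X$ is finite-dimensional (\cite{GL}, \cite{Ro2}). It also follows
from various hypotheses on Rokhlin towers and comparison (\cite{Su}, \cite{LN},
\cite{BGK}). Whether it always holds is the amenable case of
\cite[Question 6.3.1]{Ga}.

We prove here that every simple unital C$^*$-algebra with an amenable frame has
stable rank one (Theorem \ref{stable}). This contains the theorem of \cite{EHT} and
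answers the question above for all countable amenable groups. The proof rests on a
purely dynamical result (Theorem \ref{main}): an infinite minimal system of an
amenable group can be cut along a small set into small pieces which a given finite
part of the group does not connect. Here a set is small if it can be moved piecewise
into an open set chosen in advance. The pieces need not be towers, and that is why
no freeness or Rokhlin property is required.

\section{Preliminaries}

\subsection{Basic notation}\label{notation}
We write $[n]=\{1,\ldots,n\}$, and $\otimes$ is the minimal tensor product.
Throughout, $\G$ is a countable amenable group with identity $e$. A {\it $\G$-space}
is a compact Hausdorff space on which $\G$ acts by homeomorphisms, and an
{\it invariant measure} is a $\G$-invariant Radon probability measure. Two standard
facts will be used.

First, $\G$ has a F\o lner sequence $(F_n)$ with $F_n=F_n^{-1}$ (\cite{Nam}). If $f$
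is real and continuous and $\int f\,d\mu<c$ for every invariant $\mu$, then for large
$n$ we have $\sum_{g\in F_n}f(gx)<c|F_n|$ for all $x$. (Otherwise a limit of orbit
averages would be an invariant measure violating the hypothesis.)

Second, let $X$ be an infinite minimal $\G$-space and let $U$ be nonempty and open.
Finitely many translates of $U$ cover $X$, and $U$ contains infinitely many points of
each orbit. Hence for every $n$ there is a nonempty open set having $n$ translates
whose closures are pairwise disjoint and contained in $U$.

\subsection{Algebras with an amenable frame}
Let $(D,\G)$ be an amenable frame for $A$, with $D=\cx$. We write $u_g$ for $g\in\G$
regarded as an element of $A$, and make $X$ a $\G$-space by
$u_gfu_g^*=f\circ g^{-1}$. The finite sums $\sum f_gu_g$ with $f_g\in D$ are dense
in $A$.

\begin{prop}\label{examples}
The following algebras have amenable frames:
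\begin{itemize}
\item[(i)] unital AH algebras with diagonal connecting maps, as in \cite{EHT};
\item[(ii)] crossed products $\cx\rtimes\G$ of topologically free $\G$-spaces, and in
particular all simple crossed products $\cx\rtimes\G$.
\end{itemize}
\end{prop}

\begin{proof}
(i) Write $A=\varinjlim A_i$. After conjugating by constant unitaries, we may assume
that the connecting maps are block diagonal with respect to the standard matrix
units. They then preserve the algebras $D_i\subseteq A_i$ of diagonal matrices and
the finite groups $\G_i\subseteq A_i$ of tuples of constant permutation matrices. Let
$D=\varinjlim D_i$, and let $\G$ be the union of the images of the $\G_i$. This group
is locally finite, it normalises $D$, and together with $D$ it generates $A$. Suppose
that $c\in A$ commutes with $D$ and is within $\e$ of the image of $c_i\in A_i$.
Averaging the conjugates of $c_i$ by the constant diagonal matrices with entries
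$\pm1$ gives an element of $D_i$ whose image is within $\e$ of $c$. So $D$ is maximal
abelian.

(ii) If $c$ commutes with $\cx$, its Fourier coefficient at $g\neq e$ vanishes off the
fixed point set of $g$, and is therefore zero. So $\cx$ is maximal abelian. Since $\G$
is amenable, $\cx\rtimes\G$ is simple exactly when the action is minimal and
topologically free (\cite{AS}).
\end{proof}

\begin{prop}\label{basic}
Let $A$ be simple and unital, with an amenable frame $(\cx,\G)$.
\begin{itemize}
\item[(i)] $X$ is minimal, and is infinite unless $A$ is finite-dimensional.
\item[(ii)] $A$ has a tracial state.
\item[(iii)] There are $x\in X$ and a pure state $\omega$ of $A$ with the following
property: for $c\in A$ and $\e>0$ we have $\|fcf-\omega(c)f^2\|<\e$ whenever $f\in\cx$,
$0\le f\le1$, is supported sufficiently near $x$.
\end{itemize}
\end{prop}

\begin{proof}
(i) If $O\neq\emptyset$ is open and invariant, the closed span of the sets
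$\mathrm{C}_0(O)u_g$ is a nonzero ideal with an approximate unit in $\mathrm{C}_0(O)$.
Hence $O=X$. If $X$ is finite and $p$ is a minimal projection of $\cx$, then $pAp$
commutes with $\cx$ and so equals $\mathbb{C}p$. It follows that $A$ is
finite-dimensional.

(ii) The group generated by $\G$ and the unitaries of $\cx$ is abelian-by-amenable,
so it fixes a state under conjugation. Its span is dense, so that state is tracial.

(iii) By Baire's theorem, some $x$ lies on the boundary of none of the fixed point
sets of elements of $\G$. Let $\omega$ be a pure state extending evaluation at $x$.
Fix $g$, and let $f_0$ be equal to $1$ near $x$ and have small support. If $gx\ne x$,
then $f_0u_gf_0=0$. Otherwise $g$ fixes a neighbourhood of $x$ pointwise, so
$f_0u_gf_0$ commutes with $\cx$. Thus, for a finite sum $c=\sum f_gu_g$ and suitable
$f_0$, the element $f_0cf_0$ belongs to $\cx$. Its value at $x$ is
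$\omega(f_0cf_0)=\omega(c)$. The assertion follows for such $c$ by continuity of this
function, and for all $c$ by density.
\end{proof}

\subsection{Subequivalence and moves}
Let $X$ be a $\G$-space and let $I,J$ be finite sets. For $C\subseteq X\times I$
compact and $V\subseteq X\times J$ open, write $C\prec V$ if $C$ is covered by finitely
many open sets $O_l\times\{i_l\}$ for which there are $g_l\in\G$ and $j_l\in J$ making
the sets $g_lO_l\times\{j_l\}$ pairwise disjoint subsets of $V$ (cf.\ \cite{Ke}). We
abbreviate $S\times[n]$ to $nS$. If $C\prec mV$ and $C'\prec nV$, then
$C\cup C'\prec(m+n)V$. The relation $\prec$ pulls back along continuous equivariant
maps.

A {\it move} is a map from an open set $W\subseteq X\times I$ to $X\times J$, given
with a finite partition of $W$ into open sets on each of which it has a specified
form $(x,i)\mapsto(gx,j)$. If $C$ is covered by the domains of finitely many injective
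moves whose ranges are pairwise disjoint subsets of $V$, then $C\prec V$.

\begin{lemma}\label{implement}
Let $(\cx,\G)$ be an amenable frame for $A$. Let $O,U\subseteq X$ be open, and let
$C\subseteq O$ be compact with $C\prec U$. There is a contraction $v\in A$ such that
$v^*v$ belongs to $\cx$, is supported in $O$, and equals $1$ near $C$, and such that
$fv=0$ for every $f\in\cx$ vanishing on $U$.
\end{lemma}

\begin{proof}
Let $O_l$ and $g_l$ witness $C\prec U$. Choose continuous $h_l\ge0$ supported in
$O\cap O_l$ such that $\sum h_l\le1$, with equality near $C$. Put
$v=\sum_lu_{g_l}h_l^{1/2}$. As the sets $g_lO_l$ are disjoint and lie in $U$, we have
$v^*v=\sum h_l$, and $fv=0$ for $f$ as stated.
\end{proof}

\subsection{Matchings on labelled trees}\label{trees}
Fix $r\in\{2,3\}$ and a finite totally ordered set $\Lambda$ with at least $r$
elements. A {\it flag} of a tree is a vertex together with an incident edge. A
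{\it labelled tree} is an $r$-regular tree whose flags carry labels from $\Lambda$,
such that two flags sharing a vertex or an edge have different labels. A
{\it matching} assigns an incident edge to each of some set of vertices, no edge being
assigned twice. A {\it local matching} is a choice of a matching on every labelled
tree such that, for some radius $R$, the isomorphism type of the labelled $R$-ball
about a vertex determines whether that vertex is matched and, if so, the label of the
flag it uses.

\begin{lemma}\label{separate}
Given a local matching and $T\in\mathbb{N}$, there is a second local matching which
matches every vertex matched by the first, and whose unmatched vertices are at
pairwise distances greater than $T$.
\end{lemma}

\begin{proof}
Suppose that the unmatched vertices are at pairwise distances at least $\ell\ge1$. It
suffices to improve $\ell$ to $\ell+1$. The balls of radius
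$k=\lfloor(\ell-1)/2\rfloor$ about the unmatched vertices are disjoint. An {\it exit}
of such a ball is an edge with exactly one endpoint in it. Consider all the paths of
length $\ell$ joining two unmatched vertices.

If $\ell=2k+1$, the middle edge of such a path is an exit of two balls. Award it to
the ball on whose side it has the smaller label. If $\ell=2k+2$, the midpoint $z$ of
such a path lies in none of the balls, and at least two edges at $z$ are exits.
Rematch $z$ to the one of these with the least label at $z$, and award each of the
others to the ball of which it is an exit.

Each ball which has been awarded an exit selects the first one, in the lexicographic
order of the labels along paths from its centre. Each vertex of that ball is rematched
to the first edge of the path leading from it out through the selected exit. In any
other ball, the centre stays unmatched, and each other vertex is rematched to the
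first edge of its path to the centre. Vertices not yet mentioned keep their edges.

An edge inside a ball is now used once. An exit is used from inside a ball only if it
was awarded to that ball, and then its other endpoint does not use it. An edge meeting
no ball can be used only by the vertex which used it before. So we have a matching,
and it is clearly local. No vertex has become unmatched, and of two previously
unmatched vertices at distance $\ell$, at least one is now matched.
\end{proof}

Suppose now that an element of $\G$ is attached to each label. If $v,v'$ are adjacent,
and the flags of their common edge at $v$ and $v'$ carry $g$ and $g'$, put
$\gamma(v',v)=g'^{-1}g$. Extend $\gamma$ to all pairs of vertices by the rule
$\gamma(v'',v)=\gamma(v'',v')\gamma(v',v)$. For a finite set $F\subseteq\G$ and
$h\in F$, let $T_h(v)$ denote the connected component of $v$ in
$\{v' \mid \gamma(v',v)h\in F\}$.

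\begin{lemma}\label{light}
Let $r=3$. There is a nonempty finite set $F\subseteq\G$ such that, for each $n$, some
local matching matches every vertex $v$ for which $|T_h(v)|\le n$ for all $h\in F$.
\end{lemma}

\begin{proof}
Choose $F$ with $|F\cap\gamma^{-1}F|>\frac23|F|$ for each of the finitely many
possible values $\gamma$ on adjacent pairs. For $v$ as in the statement and an edge
$a$ at $v$, let $H(v,a)$ be the set of vertices separated from $v$ by $a$, and put
\[
m(v,a)=\frac1{|F|}\sum_{h\in F}\frac{|T_h(v)\cap H(v,a)|}{|T_h(v)|}.
\]
These three numbers have sum at most $1$. Assign to $v$ the edge with least label
among those with $m(v,a)\le\frac13$. This rule is local. Suppose that two such
vertices $v,v'$ are joined by $a$, and put $\gamma=\gamma(v',v)$. For
$h\in F\cap\gamma^{-1}F$ we have $T_h(v)=T_{\gamma h}(v')$. Since $H(v,a)$ and
$H(v',a)$ partition the tree, $m(v,a)+m(v',a)>\frac23$. So $a$ is not assigned twice.
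\end{proof}

\subsection{Applications of general position}
If $\psi\ge0$ is a function on a $\G$-space, then translates of its level sets, taken
at distinct positive levels, can be moved disjointly into $\{\psi>0\}$. We use this
twice. It is an elementary relative of the general position arguments of mean
dimension theory (\cite{Li}).

\begin{defn}\label{coord}
A {\it system with coordinates} is a $\G$-space $Y$ with continuous functions
$\psi_1,\psi_2:Y\to[0,1]$ whose translates separate the points of $Y$. Its
{\it base} is the open set $V=\{\psi_1+\psi_2>0\}$.
\end{defn}

\begin{lemma}\label{walls}
Let $Y$ be a system with coordinates, with base $V$, and let $\mathcal{O}$ be an open
cover of a compact set $C\subseteq Y\times I$. Then $C=C'\cup C''$ with $C',C''$
compact, where $C''\prec2V$, and $C'$ is covered by finitely many pairwise disjoint
open sets, each contained in a member of $\mathcal{O}$.
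\end{lemma}

\begin{proof}
By compactness there are a finite set $E\subseteq\G$ and $\eta>0$ with the following
property: a subset of $Y\times\{i\}$ which meets $C$, and on which the functions
$\psi_s\circ g$ ($s\in[2]$, $g\in E$) oscillate by at most $\eta$, lies in a member of
$\mathcal{O}$. For $(g,i)\in E\times I$ choose pairwise disjoint finite sets
$L_{g,i}\subseteq(0,1)$, each dividing $[0,1]$ into intervals of length at most
$\eta$, and pairwise disjoint open neighbourhoods $N_{g,i}\subseteq(0,1)$ of them. The
closed set
\[
Z=\{(y,i) \mid \psi_s(gy)\in L_{g,i}\text{ for some }s\in[2],\ g\in E\}
\]
is covered by the open sets $\{y\mid\psi_s(gy)\in N_{g,i}\}\times\{i\}$. These can be
moved onto the pairwise disjoint subsets $\psi_s^{-1}(N_{g,i})\times\{s\}$ of $2V$.
Hence $Z$ has an open neighbourhood $N$ with $\overline{N}\prec2V$. Put
$C''=C\cap\overline{N}$ and $C'=C\setminus N$.

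Partition the complement of $Z$ according to $i$ and to the components of
$[0,1]\setminus L_{g,i}$ in which the numbers $\psi_s(gy)$ lie. The parts which meet
$C$ are the required open sets.
\end{proof}

\begin{lemma}\label{spread}
Let $Y$ be a $\G$-space and let $\psi:Y\to[0,1]$ be continuous. Suppose that finitely
many translates of $\{\psi=1\}$ cover $Y$. There is a continuous $\theta:Y\to[0,1]$
such that
\[
\mu(\theta^{-1}[\alpha,\beta])\le\beta-\alpha+2\mu(\{\psi>0\})
\]
for all $\alpha\le\beta$ and all invariant measures $\mu$.
\end{lemma}

\begin{proof}
Write $Y=\bigcup_{i=1}^ng_i^{-1}\{\psi=1\}$, and put
\[
h_i(y)=\min\{1,\max\{0,n\psi(g_iy)-i+1\}\},\qquad \chi_i=h_i\prod_{j<i}(1-h_j).
\]
Then $\sum\chi_i=1$. The set $N=\bigcup_ig_i^{-1}\{\frac{i-1}n<\psi<\frac in\}$ has
measure at most $\mu(\{\psi>0\})$, and at each point outside $N$ some $\chi_i$ equals
$1$. Put $w_i=\chi_i\circ g_i^{-1}$ and $w=\sum w_i$. Then $w$ vanishes off
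$\{\psi>0\}$ and $\int w\,d\mu=1$. Define
\[
r_i=\frac{w_1+\cdots+w_i}{\max\{w,1\}},\qquad \theta(y)=\sum_i\chi_i(y)\,r_i(g_iy).
\]
By invariance,
\[
\mu(\theta^{-1}[\alpha,\beta])\le\mu(N)+
\int\bigl|\{i \mid w_i(z)=1,\ r_i(z)\in[\alpha,\beta]\}\bigr|\,d\mu(z).
\]
The numbers $r_i(z)$ with $w_i(z)=1$ are at least $1/w(z)$ apart. So the integrand is
at most $(\beta-\alpha)w(z)+1$, and it vanishes off $\{\psi>0\}$.
\end{proof}

\section{The Main Theorem}

In this section $\G$ is infinite. Given an infinite minimal $\G$-space $X$, a finite
set $K\subseteq\G$, and a nonempty open set $U$, we want to remove from $X$ a closed
set which is $\prec U$, so that what remains falls into pieces which are each $\prec U$
and are not connected to one another by $K$. Here is the plan.

We pass to the factor of $X$ generated by two functions of small support. This is a
system with coordinates, and may be far from free. In such a system, any compact set
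of small enough measure is subequivalent to fifteen copies of the base (Proposition
\ref{compare}). It then suffices to make the cut and the pieces small for all invariant
measures at once. Lemma \ref{shift} provides a suitable cut of a full shift, periodic
points included, and Lemma \ref{spread} transfers it to the factor.

The first step is modelled on the work of Glasner and Liu. They prove that $3a\le2b$
implies $a\le b$ in the clopen type semigroup of a zero-dimensional $\G$-space
(\cite[Theorem B]{GL}; see also \cite{ET}). They deduce comparison by applying this
repeatedly to a remainder which has many disjoint copies. We adopt that scheme, and
claim no novelty for the zero-dimensional content of Subsection \ref{trees} or of the
next lemma. (The use of almost invariant measures on a tree in Lemma \ref{light} is
also akin to the method of \cite{GGKN}.) Two devices let us work in arbitrary
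dimension: Lemma \ref{walls}, and the function $\rho$ in the following proof.

\begin{lemma}\label{halve}
Let $Y$ be a $\G$-space, let $W\subseteq Y\times I$ and $Q\subseteq Y\times J$ be
open, and let $C\subseteq W$ be compact. Suppose that there is an injective move
$\phi:rW\to2Q$.
\begin{itemize}
\item[(i)] If $r=3$, then $C\prec Q$.
\item[(ii)] If $r=2$, then for each $M\in\mathbb{N}$ there are compact sets $C_1,C_2$
with $C=C_1\cup C_2$, $C_1\prec Q$, and $MC_2\prec2Q$.
\end{itemize}
\end{lemma}

\begin{proof}
Form a graph, possibly with loops and multiple edges, whose vertices are the points
of $W$ and whose half-edges, or flags, are the points of $rW$. Two flags make up an
edge when their images under $\phi$ have the same $Q$-coordinate. A flag with no
partner is {\it loose}. Label the flag $(w,p)$ by $(p,\sigma,g)$, where $\sigma\in[2]$
is the last coordinate of $\phi(w,p)$ and $g$ is the group element which $\phi$ uses
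at $(w,p)$. There are finitely many labels, and flags sharing a vertex or an edge have
different ones. Since $\phi$ is an open embedding, the flags which are not loose form
an open set, on which passing to the partner is a move.

For $r=3$, take $F$ from Lemma \ref{light}, put $n=|F||I|$, and apply Lemma
\ref{separate} with $T=2n$ to the local matching of Lemma \ref{light}. For $r=2$, apply
Lemma \ref{separate} with $T=2M$ to the empty matching. In either case, let $R\ge T$
be a radius for the resulting local matching.

Take the universal cover of each component of the graph, and complete it at its loose
flags, in any way, to a labelled tree. Call $w\in W$ {\it deep} if no vertex within
distance $R$ of $w$ has a loose flag. The deep points form an open set. The labelled
$R$-ball about a lift of a deep point $w$ depends only on $w$, and is locally constant
in $w$. So the local matching either leaves all lifts of $w$ unmatched or selects a
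flag $(w,p)$, and the outcome is locally constant. The two flags of an edge are never
both selected.

We must also deal with the points which are not deep. For $f\in\mathrm{C}_c(W)$ and
$p\in[r]$, put $N_pf(w)=f(w')$ if the partner of $(w,p)$ is a flag at $w'$, and
$N_pf(w)=0$ if $(w,p)$ is loose. Then $N_pf$ is continuous on $W$. Indeed, the function
$\phi(w,p)\mapsto f(w)$ has compact support in the open set $\phi(rW)$, so its
extension by zero to $2Q$ is continuous. Put $L=R+2$, choose
$\rho_0\in\mathrm{C}_c(W)$ with $0\le\rho_0\le L$ and $\rho_0=L$ on $C$, and define
\[
\rho_{k+1}=\min\{\rho_0,\,1+N_1\rho_k,\ldots,1+N_r\rho_k\}\in\mathrm{C}_c(W).
\]
Thus $\rho_k(w)$ is the minimum, over walks from $w$ of length at most $k$, of the
length plus the value of $\rho_0$ at the end. (A walk may end with a step along a loose
flag, and the value is then $0$.) As $\rho_0\le L$, the sequence is constant from $k=L$
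on. So $\rho=\rho_L$ is continuous and satisfies
\begin{equation}\label{rho}
\rho=\min\{\rho_0,\,1+N_1\rho,\ldots,1+N_r\rho\}.
\end{equation}
By (\ref{rho}), every $w$ with $\rho(w)>L-1$ is deep. Consider the open sets
\begin{align*}
O_p'&=\{w \mid N_p\rho(w)<\min\{\rho(w),L-1\}\},\\
O_p''&=\{w \mid \rho(w)>L-1\text{ and }(w,p)\text{ is selected}\},\\
S&=\{w \mid \rho(w)>L-1\text{ and the lifts of }w\text{ are unmatched}\},
\end{align*}
and put $O_p=O_p'\cup O_p''$. If $w\in C$ and $\rho(w)<L$, then (\ref{rho}) gives
$N_p\rho(w)=\rho(w)-1$ for some $p$, so that $w\in O_p'$. Hence
$C\subseteq S\cup\bigcup_pO_p$.

Suppose that $(w,p)$ and $(w',p')$ are partners, with $w\in O_p$ and $w'\in O_{p'}$.
They are not both selected, so we may assume that $w\in O_p'$. Then $\rho(w')<L-1$ and
$\rho(w')<\rho(w)$, which exclude $w'\in O_{p'}''$ and $w'\in O_{p'}'$ respectively.
This contradiction shows that the $Q$-coordinates of the maps $\phi(\cdot,p)|_{O_p}$
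are injective moves with disjoint ranges. So every compact subset of $\bigcup_pO_p$ is
$\prec Q$.

For (i), we show that $S$ is empty. Let $v$ be a lift of a point $w=(y,i)$ of $S$.
Since $v$ is unmatched, some $T_h(v)$ contains a connected set of $n+1$ vertices which
includes $v$. These vertices are within distance $n\le R$ of $v$, so they lie over
points of $W$. By the definition of $\gamma$, they lie over points of
$Fh^{-1}y\times I$, a set with at most $n$ elements. Two of them therefore lie over the
same point. The deck transformation carrying one to the other carries $v$ to a
different lift of $w$, at distance at most $2n=T$ from $v$. Both lifts are unmatched,
which is impossible.

For (ii), let $w\in S$ and $0\le k<M$, and let $\beta_k(w)$ be the end of the
non-backtracking walk of length $k$ which leaves $w$ by the flag $(w,1)$. Each
$\beta_k:S\to W$ is a move. If $\beta_k(w)=\beta_{k'}(w')$, lift the two walks so that
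they end at the same vertex. Their initial vertices are unmatched and at distance less
than $T$, so they coincide. Hence $w=w'$ and $k=k'$. Composing with $\phi(\cdot,1)$, we
obtain an injective move $MS\to2Q$. Finally, write $C=C_1\cup C_2$ with compact sets
$C_1\subseteq O_1\cup O_2$ and $C_2\subseteq S$.
\end{proof}

\begin{prop}\label{compare}
Let $Y$ be a system with coordinates, with base $V$. Let $C\subseteq Y$ be compact and
let $\delta>0$. If
\[
\mu(C)<\delta\qquad\text{and}\qquad\int\psi_1\,d\mu>8\delta
\]
for every invariant measure $\mu$, then $C\prec15V$.
\end{prop}

\begin{proof}
We first prove two cancellation rules for an arbitrary compact set
$P\subseteq Y\times I$. Suppose that $rP\prec2nV$. The witnessing cover gives one open
cover of $P$ for each $p\in[r]$. Apply Lemma \ref{walls} to their common refinement, to
get $P=P'\cup P''$ with $P''\prec2V$. On each of the disjoint open sets covering $P'$,
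and for each $p$, use the translation belonging to one member of the $p$th cover which
contains that set. This defines an injective move $rW\to2nV$ for an open set
$W\supseteq P'$. So Lemma \ref{halve} applies to $P'$, with $Q=nV$.

For $r=3$ we conclude that $3P\prec2nV$ implies $P\prec(n+2)V$. Since
$2^h+4=2(2^{h-1}+2)$, induction on $h$ gives
\begin{equation}\label{three}
3^hP\prec(2^h+4)V\ \Longrightarrow\ P\prec5V.
\end{equation}
For $r=2$ take $M=3^h$, where $2^h\ge2n$. The set $C_2$ of Lemma \ref{halve}(ii) is
then $\prec5V$ by (\ref{three}). So $2P\prec2nV$ implies $P\prec(n+7)V$, and a second
induction gives
\begin{equation}\label{two}
2^hP\prec(2^h+14)V\ \Longrightarrow\ P\prec15V.
\end{equation}

By (\ref{two}), it remains to find a power of two $N$ with $NC\prec NV$. The set of
invariant measures is compact, so there is a continuous $\chi:Y\to[0,1]$, equal to $1$
on $C$, with $\int\chi\,d\mu<\delta$ for all of them. Take a symmetric F\o lner set $F$
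far enough along the sequence, and a power of two $N$ with
$2\delta|F|\le N\le4\delta|F|$. Then, for all $y$,
\[
\sum_{g\in F}\psi_1(gy)>2N,\qquad \sum_{g\in F}\chi(g^{-1}y)<N/2.
\]
Order $F$, and put $\tau_g(y)=\sum_{g'\le g}\psi_1(g'y)$ and
$\sigma_g(y)=\sum_{g'\le g}\chi(g'^{-1}y)$. For $k,j\in[N]$ and $g\in F$, let
$O_{k,g,j}$ be the open set of those $y$ for which
\[
\chi(y)>\tfrac23,\qquad\psi_1(gy)>0,\qquad 2k-2<\tau_g(y)<2k,\qquad
|\sigma_g(gy)-\tfrac j2|<\tfrac13.
\]
Given $y\in C$ and $k\in[N]$, the first $g$ with $\tau_g(y)>2k-2$ satisfies the second
and third conditions. As $1\le\sigma_g(gy)<N/2$, some $j$ satisfies the fourth. So the
sets $O_{k,g,j}\times\{k\}$ cover $NC$.

The sets $gO_{k,g,j}\times\{j\}$ lie in $NV$. Suppose that
$z\in gO_{k,g,j}\cap g'O_{k',g',j}$. If $g<g'$, then
$\sigma_{g'}(z)-\sigma_g(z)\ge\chi(g'^{-1}z)>\frac23$, contrary to the fourth
condition. So $g=g'$, and then $k=k'$ by the third. Hence $NC\prec NV$.
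\end{proof}

Let $\Omega=[m]^\G$ be the full shift, with $(g\xi)(h)=\xi(hg)$, and put
$\Omega_j=\{\xi\mid\xi(e)=j\}$. We shall remove F\o lner sets from the orbits one
colour at a time, in the tradition of \cite{CFW} and \cite{OW}. Without freeness one
cannot choose between overlapping sets of the same colour. Submodularity of the edge
boundary allows us to take all of them.

\begin{lemma}\label{shift}
Let $K\subseteq\G$ be finite and symmetric with $e\in K$, and let $\e>0$. There is a
finite set $F\subseteq\G$ such that, for every $m$, there are clopen sets
$Q_1,\ldots,Q_q\subseteq\Omega=[m]^\G$ with the following properties:
\begin{itemize}
\item[(i)] $KQ_i\cap Q_{i'}=\emptyset$ whenever $i\ne i'$;
\item[(ii)] each $Q_i$ is contained in $F\Omega_j$ for some $j\in[m]$;
\item[(iii)] $\mu(\bigcup_iQ_i)>1-\e$ for every invariant measure $\mu$.
\end{itemize}
\end{lemma}

\begin{proof}
Fix $\lambda>4/\e$, and a nonempty finite set $F$ with
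$\lambda\sum_{k\in K}|kF\setminus F|\le|F|/2$. The construction will not involve $\mu$.
In the estimates, $\mu$ is any invariant measure, and
\[
\cut(P,P')=\sum_{k\in K}\mu(P\cap k^{-1}P')=\cut(P',P).
\]
For $P\subseteq\Omega$ and $\xi\in\Omega$, write $P_\xi=\{g\in\G\mid g\xi\in P\}$.

A {\it step} starts from a clopen set $R$ and a colour $j$. For $\xi\in\Omega$ and a
finite set $S\subseteq R_\xi$, put
\[
\partial S=|\{(g,k)\in S\times K \mid kg\in R_\xi\setminus S\}|,\qquad
b(S)=|S|-\lambda\,\partial S.
\]
Checking each pair $(g,k)$ separately shows that
$b(S\cup S')+b(S\cap S')\ge b(S)+b(S')$. Call $S$ {\it stable} if $b(S)\ge b(S')$ for
all $S'\subseteq S$. In that case $b(S)\ge0$, and $b(T\cup S)\ge b(T)$ for every finite
$T\subseteq R_\xi$. It follows that finite unions of stable sets are stable. Let
$S(\xi)$ be the largest stable subset of $F\cap R_\xi$, which is locally constant in
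$\xi$. The step produces the clopen {\it piece} and {\it remainder}
\[
P=\bigcup_{\xi\in\Omega_j}S(\xi)\xi\subseteq R\cap F\Omega_j,\qquad R'=R\setminus P.
\]
We claim that
\begin{gather}
\lambda\,\cut(P,R')\le\mu(P),\label{paid}\\
|T|\le\lambda\,\partial T\quad\text{whenever }\xi\in\Omega_j\text{ and }
T\subseteq F\cap R'_\xi,\label{nomore}
\end{gather}
where $\partial T$ is still computed in $R_\xi$.

For any $\xi$, the set $P_\xi$ is the union of the stable sets $S(h\xi)h$ over those
$h$ with $h\xi\in\Omega_j$. Let $L\subseteq\G$ be finite, and let $T$ be the same union
restricted to $h\in F^{-1}L$. Then $T$ is stable and
$P_\xi\cap L\subseteq T\subseteq P_\xi\cap FF^{-1}L$. Hence
\[
\lambda\,|\{(g,k)\in L\times K \mid g\xi\in P,\ kg\xi\in R'\}|
\le\lambda\,\partial T\le|T|\le|P_\xi\cap FF^{-1}L|.
\]
Integration gives $\lambda|L|\cut(P,R')\le|FF^{-1}L|\mu(P)$, and (\ref{paid}) follows
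as $L$ runs through a F\o lner sequence. If (\ref{nomore}) failed, a subset of $T$
maximising $b$ would be nonempty and stable, and hence contained in $S(\xi)$. But
$S(\xi)$ is disjoint from $R'_\xi$. This proves the claim.

A {\it round} consists of steps with $j=1,\ldots,m$ in turn, each starting from the
remainder of the one before. Suppose that a round leads from $R^0$ to $R^1$. Given
$\xi$, apply (\ref{nomore}) to $T=F\cap R^1_\xi$ at the step with $j=\xi(e)$. A pair
$(g,k)$ counted by $\partial T$ has $g\xi\in R^1$, and has either $kg\notin F$ or
$kg\xi\in R^0\setminus R^1$. Integrating and dividing by $|F|$, we get
\[
\mu(R^1)\le\tfrac12\mu(R^1)+\lambda\,\cut(R^1,R^0\setminus R^1)
\le\tfrac12\mu(R^1)+\mu(R^0\setminus R^1),
\]
where the second inequality comes from summing (\ref{paid}) over the round. Thus
$\mu(R^1)\le\frac23\mu(R^0)$.

Starting from $\Omega$, perform $\ell$ rounds, where $(2/3)^\ell<\e/2$. Let
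$P_1,\ldots,P_q$ be the successive pieces and $R_1,\ldots,R_q$ the remainders. Put
$Q_i=\{\xi\mid K\xi\subseteq P_i\}$. Then (i) and (ii) hold. If $\xi\in P_i$ and
$k\xi\notin P_i$, then $k\xi$ lies in $R_i$ or in an earlier piece. So, by
(\ref{paid}), the complement of $\bigcup_iQ_i$ has measure at most
\[
\mu(R_q)+2\sum_i\cut(P_i,R_i)\le(2/3)^\ell+2/\lambda<\e.\qedhere
\]
\end{proof}

We can now put the two halves together.

\begin{thrm}\label{main}
Let a countable amenable group $\G$ act minimally on an infinite compact Hausdorff
space $X$. Let $K\subseteq\G$ be finite, and let $U\subseteq X$ be nonempty and open.
There are pairwise disjoint open sets $O_1,\ldots,O_q\subseteq X$ such that
\begin{itemize}
\item[(i)] $KO_i\cap O_{i'}=\emptyset$ whenever $i\ne i'$;
\item[(ii)] $\overline{O_i}\prec U$ for each $i$;
\item[(iii)] $X\setminus\bigcup_iO_i\prec U$.
\end{itemize}
\end{thrm}

\begin{proof}
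We may assume that $K$ is symmetric and contains $e$. Choose a nonempty open set $V_0$
with fifteen disjoint translates in $U$. Choose a continuous $\psi_1:X\to[0,1]$ which
vanishes off $V_0$ and equals $1$ on a nonempty open set. Suppose that $n_0$ translates
of $\{\psi_1=1\}$ cover $X$, and put $\delta=1/(9n_0)$.

Take $F$ from Lemma \ref{shift} with $\e=\delta/2$. Fix $m>2|F|/\delta$, let
$Q_1,\ldots,Q_q$ be the corresponding clopen sets, and let $E\subseteq\G$ be a finite
set of coordinates which determines membership in each of them. Choose $n$ with
\[
2m|E|/n<\delta/2,\qquad 2|F|/n<\delta/2.
\]
Only now do we choose $\psi_2:X\to[0,1]$. It is to be continuous, to vanish off $V_0$,
to equal $1$ on a nonempty open set, and to be such that $\{\psi_2>0\}$ has $n$ disjoint
translates.

Let $Y$ be the spectrum of the unital C$^*$-algebra generated by the translates of
$\psi_1$ and $\psi_2$. It is a factor of $X$ and a system with coordinates, and its base
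$V$ pulls back to a subset of $V_0$. So it suffices to find the sets $O_i$ in $Y$, with
$15V$ in place of $U$. The covering and disjointness properties of $\psi_1$ and $\psi_2$
pass to $Y$. Hence every invariant measure $\mu$ on $Y$ satisfies
$\int\psi_1\,d\mu\ge1/n_0>8\delta$ and $\mu(\{\psi_2>0\})\le1/n$.

Apply Lemma \ref{spread} to $\psi_2$ to obtain $\theta:Y\to[0,1]$. Put
$c(y)=\max\{1,\lceil m\theta(y)\rceil\}$, and define an equivariant Borel map
$\kappa:Y\to[m]^\G$ by $\kappa(y)(g)=c(gy)$. The function $c$ is locally constant off
the closed set $\Delta=\theta^{-1}\{1/m,2/m,\ldots,1\}$, and $\mu(\Delta)\le2m/n$. The
sets
\[
O_i=\kappa^{-1}(Q_i)\setminus E^{-1}\Delta
\]
are therefore open. They are pairwise disjoint and satisfy (i). Since $\kappa$ carries
$\mu$ to an invariant measure,
\[
\mu\Bigl(Y\setminus\bigcup_iO_i\Bigr)\le\delta/2+2m|E|/n<\delta.
\]
Each $\overline{O_i}$ lies in $F\theta^{-1}[\frac{j-1}m,\frac jm]$ for some $j$, so
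$\mu(\overline{O_i})\le|F|(1/m+2/n)<\delta$. Proposition \ref{compare} now gives (ii)
and (iii).
\end{proof}

\section{Stable Rank}

\begin{thrm}\label{stable}
Let $A$ be a simple unital C$^*$-algebra with an amenable frame.
\begin{itemize}
\item[(i)] $A$ has stable rank one.
\item[(ii)] If $A$ is infinite-dimensional, and $B$ is a simple unital C$^*$-algebra
for which $A\otimes B$ is finite, then $A\otimes B$ has stable rank one. The finiteness
hypothesis holds whenever $B$ has a tracial state.
\end{itemize}
\end{thrm}

Let us compare this with earlier results. The method of \cite{EHT} was extended by
Alboiu and Lutley to a class of diagonal ASH algebras, and through these to minimal
homeomorphisms (\cite{AL}). We recover their theorem on homeomorphisms, but do not claim
that all of their ASH algebras have amenable frames. Suzuki treated minimal almost finite
groupoids (\cite{Su}). The closest predecessor of (i) is the theorem of Li and Niu
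(\cite{LN}), which gives stable rank one for free minimal actions of amenable groups
having both the uniform Rokhlin property and Cuntz comparison of open sets. Naryshkin
verified these hypotheses for groups with finite conjugacy classes (\cite{Na}). Bell,
Geffen, and Kerr gave a shorter argument assuming the uniform Rokhlin property and
dynamical comparison, and extended it to products of such an action with another
(\cite[Theorem C]{BGK}). That result and R\o rdam's theorem on tensor products with UHF
algebras (\cite{Ro1}) are the closest predecessors of (ii).

For a general amenable group, it is recorded as open in \cite{GuL} whether every free
minimal action has the uniform Rokhlin property and comparison. We bypass that question
and do not settle it. Glasner and Liu proved $\mathcal{Z}$-stability for free minimal
actions with the topological small boundary property (\cite{GL}), and stable rank one
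then follows from \cite{Ro2}. This route is not available for Theorem \ref{stable},
since $\mathcal{Z}$-stability already fails for some minimal homeomorphisms
(\cite{GK}).

Like the proofs in \cite{EHT}, \cite{LN}, and \cite{BGK}, ours follows R\o rdam's
strategy (\cite{Ro1}) of first reducing to an element with a zero corner. In the next
two lemmas, $A$ and $B$ are as in (ii), and $(\cx,\G)$ is an amenable frame for $A$, so
that $X$ is infinite and minimal. We regard $A$ as a subalgebra of $A\otimes B$. An
element is {\it banded} if it is a finite sum $\sum_{g\in K}a_gu_g$ with
$a_g\in\cx\otimes B$. It has a {\it zero corner} if, for some nonempty open
$U\subseteq X$, it is annihilated on both sides by $\mathrm{C}_0(U)$.

\begin{lemma}\label{corner}
Let $a\in A\otimes B$ be non-invertible and let $\e>0$. There are unitaries $w,w'$ such
that $waw'$ is within $5\e$ of a banded element with a zero corner.
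\end{lemma}

\begin{proof}
Let $x$ and $\omega$ be as in Proposition \ref{basic}(iii), and let $\beta$ be a pure
state of $B$. The GNS representation $\pi$ of $\omega\otimes\beta$ is irreducible. It is
faithful because $A\otimes B$ is simple. By finiteness, neither $a^*a$ nor $aa^*$ is
invertible, so there are unit vectors $\xi_1,\xi_2$ with $\|\pi(a^*)\xi_1\|<\e$ and
$\|\pi(a)\xi_2\|<\e$. Kadison's transitivity theorem gives unitaries $w_1,w_2$ carrying
the cyclic vector to $\xi_1,\xi_2$. Put $a_1=w_1^*aw_2$. Then $\omega\otimes\beta$ takes
values less than $\e^2$ at $a_1^*a_1$ and at $a_1a_1^*$.

Since $\beta$ is pure, there is a net of positive norm-one elements $b\in B$ along which
$\|bcb-\beta(c)b^2\|\to0$ for every $c\in B$ (\cite[Proposition 2.2]{AAP}). Combining
this with Proposition \ref{basic}(iii), we find one such $b$, and $f\in\cx$ with
$0\le f\le1$ and $f=1$ near $x$, for which $a_1(f\otimes b)$ and $a_1^*(f\otimes b)$ have
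norm less than $\e$. With $b_1=\min\{2b,1\}$, it follows that
\[
\|a_1(f\otimes b_1)\|<2\e,\qquad\|a_1^*(f\otimes b_1)\|<2\e.
\]
The element $b_1$ acts as a unit on $(2b-1)_+\ne0$. As $B$ is simple, there are
$c_1,\ldots,c_n\in B$ with $b_1c_j=c_j$ and $\sum c_j^*c_j=1$.

Choose a nonempty open set $O$ and elements $g_j$ such that $O,g_1O,\ldots,g_nO$ are
disjoint subsets of $\{f=1\}$. Choose $h,h'\in\mathrm{C}_c(O)$ with values in $[0,1]$,
such that $hh'=h'$ and $h'=1$ on a nonempty open set. The element
$v=\sum_ju_{g_j}h^{1/2}\otimes c_j$ satisfies
\[
v^*v=h,\qquad v^2=0,\qquad v^*h'=0,\qquad(f\otimes b_1)v=v.
\]
Left multiplication by $v-v^*$ sends $h'$ to $vh'$, and $vh'$ to $-h'$. So the unitary
$w_3=\exp(\frac\pi2(v-v^*))$ satisfies $w_3h'=vh'$. For $a_2=w_3^*a_1w_3$ we obtain
$\|a_2h'\|<2\e$ and $\|h'a_2\|<2\e$. If $a_3$ is banded and within $\e$ of $a_2$, then
$(1-h')a_3(1-h')$ is banded, has a zero corner, and is within $5\e$ of $a_2$.
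\end{proof}

\begin{lemma}\label{invert}
A banded element with a zero corner is a limit of invertible elements of $A\otimes B$.
\end{lemma}

\begin{proof}
Let $\mathcal{G}$ be the closure of the invertible elements. It is closed under
multiplication, it contains the self-adjoint elements, and it contains $1+s$ whenever
$s^2=0$. The functions chosen below are continuous, with values in $[0,1]$.

Let $a=\sum_{g\in K}a_gu_g$, and let $Z\ne X$ be a closed set such that every function
vanishing on $Z$ annihilates $a$ on both sides. Choose an open set $Z'\supseteq Z$ and
three translates $U_0,U_1,U_2$ of one nonempty open set, such that these four sets have
pairwise disjoint closures. Apply Theorem \ref{main} to $K$ and $U_0$ to obtain
$O_1,\ldots,O_q$.

By Lemma \ref{implement} there are $y_1,y_2\in A$ such that $b_j=y_j^*y_j$ is a function
supported in $Z'$, equal to $1$ on an open neighbourhood $N$ of
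$Z\setminus\bigcup_iO_i$, and $fy_j=0$ whenever $f$ vanishes on $U_j$. In particular,
$y_1^*y_2=0$. The sets $P_i=(Z\cap O_i)\setminus N$ are compact, since the disjoint open
sets $O_i$ cover $Z\setminus N$. By the same lemma there are $v_i\in A$ such that
$p_i=v_i^*v_i$ is a function supported in $O_i\cap Z'$, equal to $1$ near $P_i$, and
$fv_i=0$ whenever $f$ vanishes on $U_0$. Put
\[
d=(1-b_1)a(1-b_2),\qquad d_i=p_idp_i,\qquad p=\sum_ip_i.
\]
Every function vanishing on $\bigcup_iP_i$ annihilates $d$ on both sides, and
$p_idp_{i'}=0$ for $i\ne i'$ by Theorem \ref{main}(i). Hence $d=pdp=\sum_id_i$.

We first treat the blocks $d_i$, using the same set $U_0$ for each. Let $z$ vanish on
$U_0$ and equal $1$ on $Z'\cup U_1\cup U_2$. Put $s_i=(d_i-1)v_i^*$. Then $zs_i=s_i$,
$s_iz=0$, $v_iz=v_i$, and $zv_i=0$. So $s_i^2=v_i^2=0$, and
\[
z(1+s_i)(1+v_i)z=z^2+d_i-p_i\in\mathcal{G}.
\]
The elements $d_i-p_i$ have pairwise products zero, and $z$ acts as a unit on them.
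Multiplying over $i$, we get $z^{2q}-p+d\in\mathcal{G}$. Let $h_0$ equal $1$ on
$\bigcup_iP_i$ and vanish off $\{p=1\}$. Let $h_1$ equal $1$ on $U_1\cup U_2$ and vanish
on $Z'$. Then
\[
(h_0+h_1)(z^{2q}-p+d)=d+h\in\mathcal{G},
\]
where $h=h_1z^{2q}$ also equals $1$ on $U_1\cup U_2$ and vanishes on $Z'$.

It remains to restore the part of $a$ which was cut away. Put
\[
s=y_1^*+(1-b_1)ay_2^*,\qquad t=y_1a+y_2.
\]
Then $st=b_1a+(1-b_1)ab_2=a-d$. We also have $sh=s$, $ht=t$, and $hs=th=hd=dh=0$, whence
$s^2=t^2=sd=dt=0$. Consequently
\[
(1+s)(d+h)(1+t)=a+h+s+t\in\mathcal{G}.
\]
Let $f$ equal $1$ on $Z$ and vanish off $Z'$. Then $fh=0$, so $sf=ft=0$, and
$a=f(a+h+s+t)f\in\mathcal{G}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{stable}]
Under the hypotheses of (ii), Lemmas \ref{corner} and \ref{invert} show that every
non-invertible element of $A\otimes B$ is a limit of invertible elements. If $B$ has a
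tracial state, then so does $A\otimes B$, by Proposition \ref{basic}(ii). This trace is
faithful by simplicity, so $A\otimes B$ is finite. This proves (ii). Part (i) is clear if
$A$ is finite-dimensional, and otherwise it is the case $B=\mathbb{C}$ of (ii).
\end{proof}

\begin{cor}\label{crossed}
The following algebras have stable rank one:
\begin{itemize}
\item[(i)] $\cx\rtimes\G$, for any minimal topologically free action of a countable
amenable group on a compact Hausdorff space;
\item[(ii)] $\mathrm{C}(X\times X')\rtimes_r(\G\times\G')$, where $\G$ acts on an infinite
space $X$ as in (i), and $\G'$ is any countable group acting minimally and topologically
freely, with an invariant measure, on a compact Hausdorff space $X'$;
\item[(iii)] $A\otimes B$, where $A$ is an infinite-dimensional simple unital diagonal AH
algebra and $B$ is a simple unital C$^*$-algebra with a tracial state.
\end{itemize}
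\end{cor}

\begin{proof}
Reduced crossed products of minimal topologically free actions are simple (\cite{AS}).
The algebra in (ii) is $(\cx\rtimes\G)\otimes(\mathrm{C}(X')\rtimes_r\G')$, and the
invariant measure gives a tracial state on the second factor. Now apply Proposition
\ref{examples} and Theorem \ref{stable}.
\end{proof}

In (iii) one may take for $B$ one of Villadsen's simple AH algebras of higher stable rank
(\cite{Vi}). Such examples also mark a limit to Theorem \ref{stable}(i). Simple unital AH
algebras of higher stable rank can have C$^*$-diagonals (\cite{LR}), so the amenable group
of unitary normalisers cannot be replaced by the assumption that $A$ is nuclear and finite
and has a Cartan subalgebra. For nonamenable groups, our results answer
\cite[Question 6.3.1]{Ga} only for the product actions in (ii).

\end{document}
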